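\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{M}}

\title[Entries of frieze patterns of type $\Lambda_p$]
{Entries of frieze patterns of type $\Lambda_p$ and a local-global principle for non-arithmetic Hecke groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

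\keywords{Circle method, Frieze pattern, Hecke group, Local-global principle, Modular embedding, Pisot number}
\subjclass[2020]{05E99, 11F06, 11P55, 11R06, 20H10}

\begin{document}

\begin{abstract}
The entries of frieze patterns of type $\Lambda_p$ are well understood for $p=3,4,6$, and it is an open problem to describe them for other $p$. We treat the four values $p=5,8,10,12$, for which $\cos^2(\pi/p)$ is a quadratic irrational. As our main result we show that, among algebraic integers with bounded Galois conjugate and outside a set of density zero, congruences are the only obstruction to being an entry. For $p=5$ there is a single obstruction, modulo $2$, and exactly three quarters of the Pisot numbers of degree two in $\Q(\sqrt5)$ occur in frieze patterns of type $\Lambda_5$. The numbers in question are the matrix entries of non-arithmetic Hecke groups. Our results are special cases of a local-global theorem for Fuchsian lattices over real quadratic fields which have a modular embedding of small energy.
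\end{abstract}

\maketitle

\section{Introduction}

Frieze patterns connect the combinatorics of polygons with arithmetic. Conway and Coxeter \cite{CC73} showed that those with positive integral entries correspond to triangulations. Holm and J{\o}rgensen \cite{HJ20} extended this to $p$-angulations, which correspond to frieze patterns of type $\Lambda_p$. These are defined by the condition that one row consists of integral multiples of $\lambda_p=2\cos(\pi/p)$.

In \cite[Section 7]{HJ20} they ask for a characterisation in terms of all entries. Building on work of Andritsch \cite{A20}, Cuntz, Holm and J{\o}rgensen \cite[Theorem 5.1]{CHJ26} found one for $p=4$ and $p=6$: the rows alternate between integers and integral multiples of $\lambda_p$. They leave all other $p\ge5$ open. We take up the question behind this problem: \emph{which numbers occur as entries?}

In Section \ref{sec:friezes} we recall that the entries are, up to sign, the non-zero matrix entries of the Hecke group $G_p$. This group is arithmetic precisely for $p=3,4,6$, and for other $p$ its entries are hard to describe. Let $\phi=\lambda_5$ be the golden ratio, and write $x'$ for the Galois conjugate of $x$. Leutbecher \cite{L74} determined the cusps of $G_5$, which fixes the columns of its elements only up to unknown units. McMullen \cite{M22} showed that the ratios $x'/x$, for $x$ a non-zero entry of $G_5$, have countable closure. So although every entry satisfies $|x'|\le|x|$, almost no element of $\Z[\phi]$ satisfying this inequality is an entry.

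We show that the opposite happens when $x'$ is bounded. The elements of $\Z[\phi]$ with bounded conjugate form a discrete subset of $\R$ of linear growth, and they are the natural substitute for the integers of the Conway--Coxeter case.
\medskip

\noindent
{\bf Theorem \ref{thm:five}.}
{\em \begin{enumerate}
\item[(a)] Every entry $x$ of a frieze pattern of type $\Lambda_5$ lies in $\Z[\phi]$ and satisfies $|x'|\le x$ and $x\not\equiv\phi^2\pmod 2$.
\item[(b)] Let $W>0$. All but $o(X)$ of the $x\in\Z[\phi]$ with $0<x\le X$, $|x'|\le W$ and $x\not\equiv\phi^2\pmod2$ are entries of frieze patterns of type $\Lambda_5$.
\end{enumerate}}
\medskip

In particular, the entries have density $3/4$ among the Pisot numbers of degree two in $\Q(\sqrt5)$. Theorem \ref{thm:even} is the corresponding statement for $p=8,10,12$. Both are deduced from the following general result. The notions used in it are explained in Definitions \ref{def:modular} and \ref{def:admissible}; admissibility is a congruence condition to a fixed modulus.
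\medskip

\noindent
{\bf Theorem \ref{thm:main}.}
{\em Let $\OO$ be the ring of integers of a real quadratic field. Let $\Gamma\subseteq\SL_2(\OO)$ be a non-cocompact lattice in $\SL_2(\R)$ which has a modular embedding of energy less than $16/25$. Fix a matrix position $(i,j)$ and $W>0$. Then all but $o(X)$ of the admissible $x\in\OO$ with $0<x\le X$ and $|x'|\le W$ occur as the $(i,j)$-entry of an element of $\Gamma$.}
\medskip

Density one theorems of this kind are known for thin subgroups and subsemigroups of $\SL_2(\Z)$, see Bourgain and Kontorovich \cite{BK10,BK14} and Kontorovich and Zhang \cite{KZ22}. For the traces of non-arithmetic Hecke groups there are heuristics and numerical data by Bogomolny and Schmit \cite{BS04}. To our knowledge, Theorem \ref{thm:main} is the first local-global theorem for the entries of a non-arithmetic lattice.

The matrices with bounded conjugate form neither a group nor a semigroup, and the first task is to find many of them. In Section \ref{sec:bounded} we do this by turning the modular embedding into a test function for a Laplace operator, in the spirit of the relation between eigenvalues and orbit growth \cite{S87}. We then show that the size, the conjugate and the residue class of a matrix can be prescribed simultaneously. In Sections \ref{sec:products} and \ref{sec:minor} we assemble such matrices into random products and apply the circle method. Products of blocks of graded sizes, and the use of a different factorisation for each range of frequencies, are ideas of Bourgain and Kontorovich \cite{BK14}, refined in \cite{FK14,H15,K15}. We prove the version needed here from scratch. Section \ref{sec:localglobal} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:application} returns to frieze patterns.

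We do not obtain a complete list of the entries: the exceptional set is only shown to have density zero. The values of $p$ for which $\lambda_p^2$ has degree at least three remain open.

\section{Frieze patterns and Hecke groups}\label{sec:friezes}

\begin{Definition}
A \emph{frieze pattern} on a polygon assigns a positive number $f_{a,b}=f_{b,a}$ to each pair of distinct vertices, such that edges receive the value $1$ and the Ptolemy relation
$$f_{a,c}f_{b,d}=f_{a,b}f_{c,d}+f_{a,d}f_{b,c}$$
holds for all $a,b,c,d$ in cyclic order. The numbers $f_{a,a+r}$ form the $r$-th row. The pattern is \emph{of type $\Lambda_p$} if its second row consists of integral multiples of $\lambda_p$. We write $E_p$ for the set of all entries of all frieze patterns of type $\Lambda_p$.
\end{Definition}

This is equivalent to the usual definition by arrays, see \cite[Section 1]{HJ20}. Put $\lambda=\lambda_p$ and $\mu(c)=\left(\begin{smallmatrix}0&-1\\1&c\end{smallmatrix}\right)$. The \emph{Hecke group} $G_p\subseteq\SL_2(\R)$ is generated by $\mu(0)$ and $\mu(\lambda)$. It contains $-1$ and all $\mu(n\lambda)$ with $n\in\Z$. Multiplication by $\mu(0)$ shows that all four matrix positions carry the same set of entries. The following is implicit in \cite{HJ20}.

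\begin{Proposition}\label{prop:entries}
The set $E_p$ consists of the absolute values of the non-zero entries of elements of $G_p$.
\end{Proposition}

\begin{proof}
With $f_{a,a}=0$, the Ptolemy relations give
\begin{equation}\label{eq:prop}
(f_{a,b-1},f_{a,b})\,\mu(f_{b-1,b+1})=(f_{a,b},f_{a,b+1}).
\end{equation}
Hence an entry in row $r$ is the $(2,2)$-entry of a product of $r-1$ matrices $\mu(n\lambda)$.

Conversely, the images of the geodesic $(0,\infty)$ under $G_p$ tile the upper half plane $\HH$ by ideal $p$-gons \cite[Section 5]{HJ20}. A vertex $a=\gamma\infty$ determines the first column $v_a$ of $\gamma$ up to sign. Given $\gamma$ with $\gamma_{21}\ne0$, finitely many tiles form an ideal polygon having $\infty$ and $\gamma\infty$ among its vertices. The numbers $f_{a,b}=|\det(v_a,v_b)|$ satisfy the Ptolemy relations and equal $1$ on edges. Moving a vertex to $\infty$ moves the vectors of its two neighbours to vectors of the form $\pm(n\lambda,1)^T$. So this frieze pattern is of type $\Lambda_p$, and $f_{\infty,\gamma\infty}=|\gamma_{21}|$.
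\end{proof}

From now on $k\subseteq\R$ is a real quadratic field with ring of integers $\OO$ and conjugation $x\mapsto x'$, applied entrywise to vectors and matrices.

\begin{Definition}\label{def:modular}
Let $\Gamma\subseteq\SL_2(\OO)$ be a lattice in $\SL_2(\R)$. A \emph{modular embedding} of $\Gamma$ is a holomorphic or antiholomorphic map $F:\HH\to\HH$ with $F(\gamma z)=\gamma'F(z)$ for all $\gamma\in\Gamma$. Let $\varrho(z)\le1$ be the factor by which $F$ scales hyperbolic lengths at $z$. The \emph{energy} $\kappa$ of $F$ is the mean of $\varrho^2$ over $\Gamma\backslash\HH$.
\end{Definition}

Let $\Gamma_5=G_5$ and $\OO=\Z[\phi]$. For $p=8,10,12$ let $\OO=\Z[\lambda^2]$, which is $\Z[\sqrt2]$, $\Z[\phi]$ and $\Z[\sqrt3]$, respectively. In these three cases $\lambda\notin k$, and the products of an even number of matrices $\mu(n\lambda)$ form a subgroup of index two in $G_p$. Its elements have the form $\left(\begin{smallmatrix}a&b\lambda\\c\lambda&d\end{smallmatrix}\right)$ with $a,b,c,d\in\OO$. We let $\Gamma_p$ be the conjugate group consisting of the corresponding matrices $\left(\begin{smallmatrix}a&b\lambda^2\\c&d\end{smallmatrix}\right)$.

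\begin{Proposition}\label{prop:energy}
The groups $\Gamma_5,\Gamma_8,\Gamma_{10},\Gamma_{12}$ have modular embeddings of energy $\frac13,\frac13,\frac12,\frac15$, respectively.
\end{Proposition}

\begin{proof}
We use the construction of Cohen and Wolfart \cite{CW90}. Let $m=2,3,3,5$ in the four cases, and $\lambda^*=2\cos(m\pi/p)$. The geodesics $\operatorname{Re}z=0$, $|z|=1$ and $\operatorname{Re}z=-\lambda/2$ bound a triangle with angles $\pi/2,\pi/p,0$. Replacing $\lambda$ by $\lambda^*$ gives a triangle with angles $\pi/2,m\pi/p,0$. The conformal map from the first triangle to the second extends by reflection to a holomorphic map $F_0:\HH\to\HH$ with $F_0(\mu(n\lambda)z)=\mu(n\lambda^*)F_0(z)$.

For $p=5$ we have $\lambda'=-\lambda^*$, and we take $F=-\overline{F_0}$. For even $p$ we have $(\lambda^2)'=(\lambda^*)^2$, and we take $F(z)=\lambda^*F_0(z/\lambda)$. The energy is the ratio of the areas of the two triangles, which is $(p-2m)/(p-2)$.
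\end{proof}

\section{Matrices with bounded conjugate}\label{sec:bounded}

In Sections \ref{sec:bounded}--\ref{sec:localglobal} we fix a non-cocompact lattice $\Gamma\subseteq\SL_2(\OO)$ with a modular embedding $F$ of energy $\kappa<16/25$. This inequality allows us to choose numbers $\delta,\delta_1$ with
\begin{equation}\label{eq:delta}
\frac45<\delta<\delta_1<\frac{1+\sqrt{1-\kappa}}2 .
\end{equation}
We use the operator norm, so that $\|\gamma\|^2=e^{d(\mathrm i,\gamma\mathrm i)}$, where $d$ is the hyperbolic distance. The symbols $\ll$ and $\asymp$ have their usual meaning.

\begin{Lemma}\label{lem:count}
There is a compact set $\Omega\subseteq\SL_2(\R)$ with the following property. For every large $t$ there is $N$ with $\log N\asymp t$ such that at least $N^{2\delta_1}$ elements $\gamma\in\Gamma$ satisfy $N\le\|\gamma\|\le2N$ and $\gamma'\in\Omega$.
\end{Lemma}

\begin{proof}
Let $\mathcal D$ be a fundamental polygon of $\Gamma$. Consider the Hilbert space of functions $\Phi(z,w)$ on $\HH\times\HH$ which satisfy $\Phi(\gamma z,\gamma'w)=\Phi(z,w)$ and are square integrable on $\mathcal D\times\HH$. The heat kernel $p_t$ of $\HH$, acting in the variable $z$, defines a self-adjoint contraction semigroup $P_t$ on this space.

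Since the spectrum of $\HH$ begins at $1/4$, there is a smooth radial function $\omega\ge0$ of compact support on $\HH$ with $\int\omega^2=1$ and with $\int|\nabla\omega|^2$ as close to $1/4$ as we like. Since $\mathcal D$ has finite area, there is a smooth $\Gamma$-invariant function $0\le\chi\le1$, compactly supported modulo $\Gamma$, such that $\int_{\mathcal D}(1-\chi)$ and $\int_{\mathcal D}|\nabla\chi|^2$ are as small as we like. Put
$$\Phi(z,w)=\chi(z)\,\omega\big(d(F(z),w)\big).$$
As $F$ is conformal, and $\int\omega(d(F(z),w))^2dw$ does not depend on $z$, we get
$$R:=\frac{\|\nabla_z\Phi\|^2}{\|\Phi\|^2}
=\frac{\int_{\mathcal D}|\nabla\chi|^2+\int|\nabla\omega|^2\cdot\int_{\mathcal D}\chi^2\varrho^2}{\int_{\mathcal D}\chi^2}.$$
So $R$ can be made arbitrarily close to $\kappa/4$, and we may assume $\frac12+\sqrt{\frac14-R}>\delta_1$. The spectral theorem and Jensen's inequality give $\langle P_t\Phi,\Phi\rangle\ge e^{-Rt}\|\Phi\|^2$.

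On the other hand,
$$\langle P_t\Phi,\Phi\rangle=\sum_{\gamma\in\Gamma/(\Gamma\cap\{\pm1\})}\int_{\mathcal D}\int_{\mathcal D}p_t(z,\gamma z_1)\int_\HH\Phi(z,w)\Phi(\gamma z_1,w)\,dw\,dz_1\,dz .$$
Only bounded $z,z_1$ contribute. The inner integral is bounded, and it vanishes unless $d(F(z),\gamma'F(z_1))$ is bounded, that is, unless $\gamma'$ lies in a certain compact set $\Omega$.

Let $n_r$ be the number of $\gamma$ with $\gamma'\in\Omega$ and $r\le d(\mathrm i,\gamma\mathrm i)<r+1$. By discreteness, $n_r\ll e^r$. For $t\ge1$ the heat kernel at distance $r$ is $\ll(1+r)\exp(-\frac t4-\frac r2-\frac{r^2}{4t})$, see \cite{DM88}. Hence the terms with $r>10t$ contribute $O(e^{-t})$, and some integer $r\le10t$ satisfies
$$n_r\gg t^{-2}\exp\Big(\big(\tfrac14-R\big)t+\frac r2+\frac{r^2}{4t}\Big)\ge t^{-2}\exp\Big(r\Big(\tfrac12+\sqrt{\tfrac14-R}\Big)\Big).$$
The first inequality together with $n_r\ll e^r$ forces $r\gg t$. Now take $N=e^{r/2}$.
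\end{proof}

\begin{Corollary}\label{cor:dense}
\begin{enumerate}
\item[(a)] For every subgroup $\Gamma_1$ of finite index in $\Gamma$, the group $\Gamma_1'$ is dense in $\SL_2(\R)$.
\item[(b)] There is an integer $q_0\ge1$ such that, for every multiple $q$ of $q_0$, the image of $\Gamma$ in $\SL_2(\OO/q\OO)$ contains all matrices congruent to $1$ modulo $q_0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The groups $\Gamma$ and $\Gamma'$ are Zariski dense in $\SL_2$, and $\Gamma'$ is not discrete by Lemma \ref{lem:count}. So the Lie algebra of the closure of $\Gamma'$ is a non-zero ideal, and $\Gamma'$ is dense. Part (a) follows because $\SL_2(\R)$ is connected.

The pairs $(\gamma,\gamma')$ are Zariski dense in $\SL_2\times\SL_2$. Otherwise, by Goursat's lemma, $\gamma\mapsto\gamma'$ would be a conjugation up to sign on a subgroup of finite index, and $\Gamma'$ would be discrete. The strong approximation theorem \cite[Theorem 5.4]{N87} says that a finitely generated Zariski dense group of integral points in a simply connected semisimple group over $\Q$ has open closure in the group of profinite integral points. Applying it to the restriction of scalars of $\SL_2$ from $k$ to $\Q$ gives (b).
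\end{proof}

The next result lets us prescribe a matrix in the two real embeddings and modulo $q$ at the same time. Its first step uses cross ratios, as in Dal'bo's argument \cite{D99} that length spectra are not contained in discrete groups.

\begin{Proposition}\label{prop:approx}
Let $Y$ be a real $2\times2$ matrix of rank one, and let $h\in\SL_2(\R)$, $g\in\Gamma$, $q\ge1$ and $\tau>0$. For every sufficiently large real number $S$ there is $\gamma\in\Gamma$ with
$$\|\gamma/S-Y\|<\tau,\qquad\|\gamma'-h\|<\tau,\qquad\gamma\equiv g\pmod q.$$
\end{Proposition}

\begin{proof}
Call $\gamma$ \emph{$\tau$-neutral} if $\gamma\equiv1\pmod q$ and $\|\gamma'-1\|<\tau$. Elements of finite order in $\SL_2(\OO)$ have only finitely many traces. So by Corollary \ref{cor:dense}\,(a) there is $b\in\Gamma$ such that $b'$ is elliptic of infinite order. Then $b$ is hyperbolic, because $\Gamma$ is discrete. After squaring we may assume that its larger eigenvalue is $\xi>1$.

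For each $\Gamma$-conjugate $c$ of $b$ we have $\xi^{-m}c^m\to E_c$ as $m\to\infty$, where $E_c$ is a projection of rank one. Put $E=E_b$. By recurrence in compact groups, the set of $m$ for which $b^m$ and $c^m$ are both $\tau$-neutral has bounded gaps.
\smallskip

\noindent\emph{Step 1.} Let $U$ be the set of $t\in\R^\times$ such that, for every $\tau$, there are $\tau$-neutral $\gamma_1,\gamma_2$ and $S\in\R^\times$ with $\|\gamma_1/S-E\|<\tau$ and $\|\gamma_2/S-tE\|<\tau$. Since $E^2=E$, this is a closed subgroup of $\R^\times$. We claim that $U=\R^\times$.

Let $c=\gamma b\gamma^{-1}$ and $t=\tr(EE_c)$, so that $EE_cE=tE$. As $m\to\infty$,
$$\xi^{-5m}\,b^mc^{2m}b^{2m}\to tE,\qquad\xi^{-5m}\,b^mc^mb^mc^mb^m\to t^2E .$$
Thus $t\in U$ whenever $t\ne0$. In an eigenbasis of $b$, the number $t$ is the product of the diagonal entries of $\gamma$.

Take $\gamma=g_1P^ng_2$, where $P\in\Gamma$ is unipotent, $P\ne1$ and $g_1,g_2\in\Gamma$. Then $t$ is a polynomial in $n$ of degree at most two. Its coefficient of $n^2$ is the product of the diagonal entries of the rank one matrix $g_1(P-1)g_2$. The image and the kernel of this matrix can be chosen independently in dense subsets of $\mathbb P^1(\R)$, so we can make the coefficient negative. Then $U$ contains negative numbers, and it contains the quotients $t(n+1)/t(n)$ for large $n$. These tend to $1$ and differ from $1$, which proves the claim.
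\smallskip

\noindent\emph{Step 2.} We show that for every $\tau$, and every $S\in\R^\times$ of sufficiently large absolute value, there is a $\tau$-neutral $\gamma$ with $\|\gamma/S-E\|<\tau$.

Let $D$ bound the gaps in the set of $m$ for which $b^m$ is $(\tau/3)$-neutral. Choose a fine finite net $t_1,\dots,t_n$ in $\pm[1,\xi^D]$. For each $t_l$ choose a pair $(\gamma_{1,l},\gamma_{2,l})$ as in the definition of $U$, with an error much smaller than $\tau/n$. Let $\beta_l$ be the product $\gamma_{1,1}\cdots\gamma_{1,n}$ with its $l$-th factor replaced by $\gamma_{2,l}$. Then the $\beta_l$ are as neutral as we like, and $\beta_l/S_0$ is as close to $t_lE$ as we like, for a number $S_0$ independent of $l$. Given $S$, choose $m$ such that $b^m$ is $(\tau/3)$-neutral and $S/(S_0\xi^m)\in\pm[1,\xi^D]$. Choose $t_l$ close to this quotient. Then $\gamma=\beta_lb^m$ works.
\smallskip

\noindent\emph{Step 3.} By Corollary \ref{cor:dense}\,(a) there is $\gamma_0\equiv g\pmod q$ with $\gamma_0'$ close to $h$. Choose conjugates $c_1,c_2$ of $b$ such that the attracting line of $c_1$ is close to the image of $Y$, and the repelling line of $c_2$ is close to the kernel of $Y$. Hyperbolic elements of $\Gamma$ with one common fixed point have both in common. So we may also assume that the image of $\gamma_0E$ is not the repelling line of $c_1$, and that the kernel of $E$ is not the attracting line of $c_2$.

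Fix a large $m$ for which $c_1^m$ and $c_2^m$ are very nearly neutral. The rank one matrix $c_1^m\gamma_0Ec_2^m$ has almost the same image and kernel as $Y$, so a non-zero multiple of it is close to $Y$. The elements $c_1^m\gamma_0\gamma c_2^m$, with $\gamma$ from Step 2 for a sufficiently small error, prove the proposition.
\end{proof}

\section{Random products}\label{sec:products}

Let $J$ be the $2\times2$ matrix with all entries $1$, and let
$$\mathcal K=\{h\in\SL_2(\R):\|h-1\|\le1/2\}.$$
A matrix is \emph{$C$-balanced} if its entries are positive and any two of them have ratio at most $C$. Any product of $C$-balanced matrices is $C^2$-balanced. For $C$-balanced $g,h$ we have $\|gh\|\asymp\|g\|\|h\|$, with constants depending only on $C$.

\begin{Lemma}\label{lem:blocks}
There is $C_0$ such that for every $\varepsilon>0$ there are finite sets $\Xi_r\subseteq\Gamma$ and elements $g_r\in\Xi_r$, for $r\ge1$, with the following properties.
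\begin{enumerate}
\item[(i)] Each $g\in\Xi_r$ is $C_0$-balanced, its entries lie within a factor $e^{\pm\varepsilon/r^2}$ of those of $g_r$, and $\|g'(g_r')^{-1}-1\|\le\varepsilon/r^2$.
\item[(ii)] We have $\log\|g_r\|\asymp r$ and $|\Xi_r|\ge\|g_r\|^{2\delta}$.
\item[(iii)] We have $(g_1\cdots g_r)'\in\mathcal K$ for all $r$.
\end{enumerate}
There are also $\tilde\Xi_r$ and $\tilde g_r$ with the same properties, except that (iii) is replaced by $(\tilde g_r\cdots\tilde g_1)'\in\mathcal K$.
\end{Lemma}

\begin{proof}
Let $Y$ have rank one and norm one, and let $h_1\in\Omega$ and $h\in\mathcal K$. Choose vectors $y_1,y_2$ with $y_1^TYy_2>0$. By Proposition \ref{prop:approx} there are $f_1,f_2\in\Gamma$ which are close in direction to $(1,1)^Ty_1^T$ and $y_2(1,1)$, and whose conjugates are close to $h^{-1}$ and $h_1^{-1}$. Then $f_1Yf_2$ has positive entries, and $hf_1'h_1f_2'$ lies in the interior of $\mathcal K$.

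These are open conditions, and the triples $(Y,h_1,h)$ form a compact set. So there are a finite set $\mathcal F\subseteq\Gamma$ and a number $C_0$ with the following property. If $\|\gamma\|$ is large, $\gamma'\in\Omega$ and $h\in\mathcal K$, then for some $f_1,f_2\in\mathcal F$ the matrix $f_1\gamma f_2$ is $C_0$-balanced and $h(f_1\gamma f_2)'\in\mathcal K$.

Suppose that $g_1,\dots,g_{r-1}$ have been chosen. Apply this with $h=(g_1\cdots g_{r-1})'$ to the elements given by Lemma \ref{lem:count} for $t=t_0+r$. We get $\gg N^{2\delta_1}$ balanced matrices of norm $\asymp N$ with conjugates in $\mathcal K^{-1}\mathcal K$. They can be split into $(r/\varepsilon)^{O(1)}$ classes, each of which satisfies (i) with respect to any of its members. Let $\Xi_r$ be the largest class. Since $\delta_1>\delta$, property (ii) holds if $t_0$ is large in terms of $\varepsilon$. The second family is constructed symmetrically.
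\end{proof}

Fix a position $(i,j)$ and a large number $X$. Let $n$ and $m$ be maximal such that $L_0=g_1\cdots g_n$ and $R_0=\tilde g_m\cdots\tilde g_1$ have norm at most $X^{1/2}e^{-\sqrt{\log X}}$. Then $n,m\asymp\sqrt{\log X}$, and
$$S:=X/(L_0JR_0)_{ij}\quad\text{satisfies}\quad\log S\asymp\sqrt{\log X}.$$
Choose $\gamma_r\in\Xi_r$ and $\tilde\gamma_r\in\tilde\Xi_r$ uniformly and independently at random, and put $L=\gamma_1\cdots\gamma_n$ and $R=\tilde\gamma_m\cdots\tilde\gamma_1$.

The errors in (i) are summable. By (iii), moving them to the outer end of $L'$ or $R'$ enlarges each of them only by a bounded factor. So we can fix $\varepsilon$ such that, for all values of $L$ and $R$,
\begin{equation}\label{eq:LR}
\frac12\le\frac{(LJR)_{ij}}{(L_0JR_0)_{ij}}\le2,\qquad L'=h_LL_0',\qquad R'=R_0'h_R,
\end{equation}
where $\|h_L-1\|\le\frac1{10}$ and $\|h_R-1\|\le\frac1{10}$.

\begin{Definition}
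Fix a compact set $\mathcal K_1\subseteq\SL_2(\R)$. A \emph{connector} is an element $\gamma_0\in\Gamma$ with all entries in $[S/8,4S]$ and with $\gamma_0'\in\mathcal K_1$. We write $\nu_{\gamma_0}$ for the distribution on $\OO$ of the $(i,j)$-entry of
$$L\gamma_0R=\gamma_1\cdots\gamma_n\,\gamma_0\,\tilde\gamma_m\cdots\tilde\gamma_1 .$$
A \emph{segment} is a product of consecutive factors in this expression. Its \emph{size} is the norm obtained when each $\gamma_r$ and $\tilde\gamma_r$ with $r\ge1$ is replaced by $g_r$ and $\tilde g_r$.
\end{Definition}

From now on, implied constants may depend on $\Gamma$, on the blocks and on $\mathcal K_1$, but not on $X$ or on the connector. We write $B^{o(1)}$ for a factor between $\exp(-C\sqrt{\log B})$ and $\exp(C\sqrt{\log B})$, where $B\ge2$ and $C$ is such a constant. The \emph{slope} of a positive vector is the ratio of its coordinates.

\begin{Lemma}\label{lem:segments}
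\begin{enumerate}
\item[(a)] A non-empty segment $g$ of size $M$ has all entries $\asymp M$, and $\|g'\|\ll1$. The whole product has size $\asymp X$.
\item[(b)] An initial or final segment of size at most $B$ has $O(\sqrt{\log B})$ factors. Each of them, and also the next factor, has norm at most $B^{o(1)}$.
\item[(c)] Let $g$ be a non-empty segment of size $M$, contained in an initial or final segment of size at most $B$. The probability that the slope of a given row or column of $g$ lies in a given interval of length $O(M^{-2})$ is at most $M^{-2\delta}B^{o(1)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{lem:blocks}. For (b), note that $B\ge X^{1/3}$ as soon as the initial or final segment reaches the connector.

We prove (c) for columns; the proof for rows is symmetric. If $g\in\Gamma$ has all entries $\asymp M$, then the slopes of its two columns differ by $O(M^{-2})$. Suppose $g^*\in\Gamma$ is another such matrix, with column slopes within $O(M^{-2})$ of those of $g$. The entries of $g^{-1}g^*$ are determinants of pairs of columns, so they are bounded. Since $\Gamma$ is discrete, a given interval of length $O(M^{-2})$ leaves $O(1)$ possibilities for $g$.

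The column slopes of $g$ lie between those of each initial partial product of $g$. So the same argument leaves $O(1)$ possibilities for each of these partial products. By (b), at most $B^{o(1)}$ sequences of factors are possible. By Lemma \ref{lem:blocks}\,(ii) and (b), each sequence has probability at most $M^{-2\delta}B^{o(1)}$.
\end{proof}

\section{The minor arcs}\label{sec:minor}

Embed $k$ in the ring $\R^2$ by $x\mapsto(x,x')$, and let $\OO^*$ be the inverse different. The dual group of $\OO$ is the torus $\T=\R^2/\OO^*$, which we give the Haar measure of total mass one. For a finitely supported function $\nu$ on $\OO$ put
$$\widehat\nu(\theta)=\sum_x\nu(x)\exp\big(2\pi\mathrm i(x\theta_1+x'\theta_2)\big).$$
We use the same notation for functions on $\OO^2$, whose dual group is $\T^2$.

\begin{Definition}
Consider a decomposition $\theta=\xi+\beta$ with $\xi\in k$ and $\beta=(\beta_1,\beta_2)\in\R^2$. Let $Q$ be the norm of the ideal $\mathfrak q=\{z\in\OO:z\xi\in\OO^*\}$, and put
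$$K_1=\max(1,X|\beta_1|),\qquad K_2=\max(1,|\beta_2|).$$
The \emph{level} of the decomposition is $QK_1K_2$. Let $\MM(A)\subseteq\T$ be the set of points which have a decomposition of level at most $A$.
\end{Definition}

For fixed $A$, only finitely many $\xi$ modulo $\OO^*$ occur. Hence
\begin{equation}\label{eq:majorsize}
\meas\MM(A)\ll_A1/X .
\end{equation}

We need a form of the large sieve. For $M\ge1$, let $\mathcal C_M\subseteq(\R^2)^2$ be the box in which both coordinates $\zeta$ satisfy $|\zeta_1|\le c_0/M$ and $|\zeta_2|\le c_0$. Here $c_0$ is a small constant. A \emph{cell} is a translate of the image of $\mathcal C_M$ in $\T^2$.

\begin{Lemma}\label{lem:sieve}
Let $u,v\in\OO^2$ be independent random vectors with finitely many values. Suppose that $|u|\ll M$ and $|u'|\ll1$, and that $u$ takes each value with probability at most $\pi_u$. Let $\nu$ be the distribution of $u_1v_1+u_2v_2$. For every measurable $Z\subseteq\T$,
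$$\int_Z|\widehat\nu|^2\ll M^2\pi_u\,\sup_{\mathcal C}\ \mathbb E_v\meas\{\theta\in Z:\theta v\in\mathcal C\},$$
where $\mathcal C$ runs through the cells.
\end{Lemma}

\begin{proof}
Let $\sigma$ be the distribution of $u$. Then $\widehat\nu(\theta)=\mathbb E_v\widehat\sigma(\theta v)$, so $|\widehat\nu(\theta)|^2\le\mathbb E_v|\widehat\sigma(\theta v)|^2$. Let $w(u)$ be the mean over $\zeta\in\mathcal C_M$ of the value at $u$ of the character $\zeta$. For small $c_0$, the box $\mathcal C_M$ injects into $\T^2$ and $w\ge1/2$ on the support of $\sigma$. Now $\widehat\sigma(\psi)$ is the mean of $\widehat{\sigma/w}$ over $\psi+\mathcal C_M$, a set of measure $\asymp M^{-2}$. Therefore
$$|\widehat\sigma(\psi)|^2\ll M^2\int_{\psi+\mathcal C_M}|\widehat{\sigma/w}|^2 .$$
Put $\psi=\theta v$, integrate over $\theta\in Z$, and average over $v$. The claim follows, since $\int_{\T^2}|\widehat{\sigma/w}|^2\le4\pi_u$ by Parseval's identity.
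\end{proof}

By \eqref{eq:delta} we can fix $\alpha$ with $2-2\delta<\alpha<2/5$.

\begin{Proposition}\label{prop:minor}
There is $c>0$ such that for all large $X$, all connectors $\gamma_0$ and all $2\le A\le X^\alpha$,
$$\int_{\T\setminus\MM(A)}|\widehat{\nu_{\gamma_0}}|^2\ll\frac{A^{-c}}X .$$
\end{Proposition}

\begin{proof}
Write $\nu=\nu_{\gamma_0}$. We shall cut the product into a non-empty initial segment, of size $M$, and a non-empty remainder. Let $u$ be the $i$-th row of the former and $v$ the $j$-th column of the latter. By Lemma \ref{lem:segments}, $v$ is positive with both coordinates $\asymp X/M$, and $|v'|\asymp1$. Moreover $v$ is primitive, that is, its coordinates generate $\OO$.

Given $Z$ and a cell $\mathcal C$, call $(\theta,v)$ a \emph{hit} if $\theta\in Z$ and $\theta v\in\mathcal C$. Any two hits satisfy
\begin{equation}\label{eq:hit}
\theta v-\theta^*v^*\in(\OO^*)^2+2\mathcal C_M .
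\end{equation}

\noindent\emph{Step 1: the set $Z=\T\setminus\MM(X^\alpha)$.} Cut so that the final segment has size $V$, where $V^2=X^{\alpha}X^{o(1)}$ and $V^2$ is at most a small constant times $X^\alpha$. Then $M\asymp X/V$.

Take two hits and put $D=\det(v,v^*)$, so that $|D|\ll V^2$ and $|D'|\ll1$. Taking the determinant of \eqref{eq:hit} with $v^*$ gives $D\theta=y+\zeta$, where $y\in\OO^*$, $|\zeta_1|\ll V^2/X$ and $|\zeta_2|\ll1$. If $D\ne0$, then the decomposition $\theta=y/D+\zeta/D$ has
$$Q\le|DD'|,\qquad K_1\ll V^2/|D|,\qquad K_2\ll1/|D'| .$$
Its level is $\ll V^2$, contradicting $\theta\in Z$. So the vectors $v$ of all hits have the same slope. By Lemma \ref{lem:segments}\,(c), their total probability is at most $V^{-2\delta}X^{o(1)}$.

Now take two hits with the same $v$, and write $(\theta-\theta^*)v=y+\zeta$ as in \eqref{eq:hit}. The element $\det(y,v)=-\det(\zeta,v)$ of $\OO^*$ has norm $O(V/M)$, so it is zero for large $X$. Since $v$ is primitive, $y\in\OO^*v$. Thus, modulo $\OO^*$, the two coordinates of $\theta-\theta^*$ are $O(1/X)$ and $O(1)$. So for each $v$ the hits form a set of measure $O(1/X)$.

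By Lemma \ref{lem:segments}\,(c) we may take $\pi_u=M^{-2\delta}X^{o(1)}$, and Lemma \ref{lem:sieve} gives
\begin{equation}\label{eq:top}
\int_Z|\widehat\nu|^2\ll X^{-1}M^{2-2\delta}V^{-2\delta}X^{o(1)}=X^{-1}X^{2-2\delta-\alpha}X^{o(1)} .
\end{equation}

\noindent\emph{Step 2: levels between $A$ and $2A$, for $2\le A\le X^\alpha$.} Let $K\le2A$ be a power of two. Let $Z$ be the set of $\theta$ having a decomposition with
$$A<QK_1K_2\le2A,\qquad K\le K_1<2K,$$
and fix such a decomposition for each $\theta\in Z$. Using Lemma \ref{lem:segments}\,(b), cut the product into four segments $a_1a_2a_3a_4$ as follows, where $C$ is a large constant.
\begin{itemize}
\item The segment $a_1$ has size $M\ge CA^2$, with $M=A^2A^{o(1)}$.
\item The segment $a_2$ has size $M_2\le K^{1/2}$, with $M_2=K^{1/2}A^{o(1)}$.
\item The segment $a_4$ has size $M_4=(A/K)^{1/2}A^{o(1)}$, and either it is empty or $M_4^2\le A/(CK)$.
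\end{itemize}
The segment $a_2$ may also be empty, and empty segments have size $1$. There is room for a non-empty segment $a_3$, because $5\alpha/2<1$. By convexity it suffices to bound $\int_Z|\widehat\nu|^2$ with $a_3$ held fixed. Then $u$ is a row of $a_1$, and $v=a_2a_3v_4$, where $v_4$ is a column of $a_4$.

Take two hits, with decompositions $\xi+\beta$ and $\xi^*+\beta^*$. By \eqref{eq:hit} there is $y\in(\OO^*)^2$ such that
$$\xi v-\xi^*v^*-y\in-(\beta v-\beta^*v^*)+2\mathcal C_M .$$
Let $z\in k$ be a coordinate of the left side. Then $|z|\ll K/M$ and $|z'|\ll K_2+K_2^*$. If $z\ne0$, then $z\mathfrak q\mathfrak q^*\subseteq\OO^*$ gives $|zz'|\gg1/(QQ^*)$. This would imply
$$M\ll QQ^*K(K_2+K_2^*)\ll A^2,$$
which is false for large $C$. Consequently
\begin{equation}\label{eq:split}
\xi v\equiv\xi^*v^*\pmod{(\OO^*)^2},\qquad\beta v-\beta^*v^*\in2\mathcal C_M .
\end{equation}

Fix the first hit. Given $v^*$, the first relation determines $\xi^*$ modulo $\OO^*$, as $v^*$ is primitive. The second determines $\beta_1^*$ up to $O(1/X)$ and $\beta_2^*$ up to $O(1)$. So for each vector the hits again form a set of measure $O(1/X)$.

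Next put $D=\det(v,v^*)$. Taking determinants with $v^*$ in \eqref{eq:split}, and using the trivial bounds $|D|\ll|v|^2$ and $|D'|\ll1$, we obtain
\begin{equation}\label{eq:D}
D\in\mathfrak q,\qquad|D|\ll|v|^2/K,\qquad|D'|\ll1/K_2 .
\end{equation}
By the second condition, the slopes of the vectors of all hits lie in an interval of length $O(1/K)$. If $a_2$ is non-empty, the slope of $v$ lies between the column slopes of $a_2$. So by Lemma \ref{lem:segments}\,(c), the values of $a_2$ occurring in hits have total probability at most $M_2^{-2\delta}A^{o(1)}$.

Suppose that two hits have the same value of $a_2$, and that $a_4$ is non-empty. Then $D=\det(v_4,v_4^*)$, and \eqref{eq:D} gives
$$|DD'|\ll\frac{M_4^2}{K_2}\le\frac A{CKK_2}<\frac{2Q}C .$$
Since $D\in\mathfrak q$ and $C$ is large, $D=0$. So for each value of $a_2$, the values of $a_4$ occurring in hits have total probability at most $M_4^{-2\delta}A^{o(1)}$. The last two probability bounds hold trivially for empty segments.

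As $M_2M_4=A^{1/2}A^{o(1)}$, Lemma \ref{lem:sieve} yields
$$\int_Z|\widehat\nu|^2\ll X^{-1}M^{2-2\delta}(M_2M_4)^{-2\delta}A^{o(1)}=X^{-1}A^{4-5\delta}A^{o(1)} .$$
Summing over the $O(\log A)$ values of $K$, we get the same bound for the integral over $\MM(2A)\setminus\MM(A)$.

Both exponents $4-5\delta$ and $2-2\delta-\alpha$ are negative. Summing this bound over dyadic levels and adding \eqref{eq:top} proves the proposition.
\end{proof}

\section{A local-global principle}\label{sec:localglobal}

\begin{Definition}\label{def:admissible}
Let $q_0$ be as in Corollary \ref{cor:dense}. An element $x\in\OO$ is \emph{admissible} for the position $(i,j)$ if it is congruent modulo $q_0$ to the $(i,j)$-entry of an element of $\Gamma$.
\end{Definition}

For a multiple $q$ of $q_0$, let $\sigma_q(x)$ be the proportion of matrices in the image of $\Gamma$ modulo $q$ whose $(i,j)$-entry is congruent to $x$. Put
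$$\mathfrak s_q(x)=\prod_{\mathfrak p\mid q,\ \mathfrak p\mid x}\Big(1-\frac1{N\mathfrak p}\Big),$$
where $\mathfrak p$ runs through prime ideals of $\OO$. The next lemma shows in particular that an admissible element is congruent to an entry modulo every integer.

\begin{Lemma}\label{lem:local}
Uniformly in $q$, we have $\sigma_q(x)\gg q^{-2}\mathfrak s_q(x)$ for all admissible $x$, and the mean of $\mathfrak s_q^{-2}$ over $\OO/q\OO$ is $O(1)$.
\end{Lemma}

\begin{proof}
Let $x\equiv g_{ij}\pmod{q_0}$ with $g\in\Gamma$. By Corollary \ref{cor:dense}\,(b), the image of $\Gamma$ modulo $q$ contains all matrices of determinant one congruent to $g$ modulo $q_0$. They form a fixed positive proportion of this image. Their $j$-th columns are uniformly distributed among the primitive vectors congruent to the $j$-th column of $g$ modulo $q_0$.

Let $\mathfrak p^e$ divide $q$ exactly. If $\mathfrak p^f$ divides $q_0$ exactly and $f\ge1$, then the $i$-th coordinate is congruent to $x$ modulo $\mathfrak p^e$ with probability $N\mathfrak p^{f-e}$. If $\mathfrak p\nmid q_0$, this probability is at least $N\mathfrak p^{-e}$ for $\mathfrak p\nmid x$, and at least $N\mathfrak p^{-e}(1-1/N\mathfrak p)$ for $\mathfrak p\mid x$. Multiplying these gives the first claim. The mean in the second claim is $\prod_{\mathfrak p\mid q}(1+O(N\mathfrak p^{-2}))$.
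\end{proof}

\begin{Theorem}\label{thm:main}
Let $\OO$ be the ring of integers of a real quadratic field. Let $\Gamma\subseteq\SL_2(\OO)$ be a non-cocompact lattice in $\SL_2(\R)$ which has a modular embedding of energy less than $16/25$. Fix a matrix position $(i,j)$ and $W>0$. Then all but $o(X)$ of the admissible $x\in\OO$ with $0<x\le X$ and $|x'|\le W$ occur as the $(i,j)$-entry of an element of $\Gamma$.
\end{Theorem}

\begin{proof}
By dyadic summation it suffices to treat
$$\mathcal B=\{x\in\OO:X/2<x\le X,\ |x'|\le W\}.$$
Multiplication by a suitable unit turns this long thin rectangle into one of bounded eccentricity. Hence $|\mathcal B|\asymp X$, and $\mathcal B$ becomes equidistributed modulo any fixed $q$ as $X\to\infty$. Let $\mathcal E$ be the set of admissible $x\in\mathcal B$ which are not $(i,j)$-entries.

Let $H_0\in\SL_2(\Z)$ be a signed permutation matrix with $(i,j)$-entry $0$. Let $H(t)\in\SL_2(\R)$ be obtained from it by changing this entry to $t$. Put $I=[-2W-2,2W+2]$, and let $\mathcal K_1$ be a compact neighbourhood of $\mathcal K^{-1}H(I)\mathcal K^{-1}$.

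We fix a large integer $A$, put $q=q_0\,A!$, choose $\tau>0$ small in terms of $A$, and finally let $X\to\infty$. Implied constants below do not depend on $A$, $q$ or $\tau$.
\smallskip

\noindent\emph{Step 1: a random connector.} Choose $s$, $t$ and $\bar g$ uniformly and independently, where $s$ and $t$ lie in grids of mesh $\tau/10$ in $[1/4,2]$ and in $I$, and $\bar g$ lies in the image of $\Gamma$ modulo $q$. For large $X$ there is, for each such triple, a connector $\gamma_0$ with
$$\|\gamma_0/S-sJ\|<c_1\tau,\qquad\|\gamma_0'-(L_0')^{-1}H(t)(R_0')^{-1}\|<c_1\tau,\qquad\gamma_0\equiv\bar g\pmod q,$$
where $c_1$ is a small constant. This follows from Proposition \ref{prop:approx}, because $S\to\infty$ and the targets for $\gamma_0'$ may be taken from a finite net in $\mathcal K_1$. Let $\nu$ be the average of the measures $\nu_{\gamma_0}$. It is supported on $(i,j)$-entries of $\Gamma$, so it vanishes on $\mathcal E$.

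Put $\mathcal Y=\{y\in q\OO:|y|\le\tau X,\ |y'|\le\tau\}$. We claim that
\begin{equation}\label{eq:cell}
\nu(x+\mathcal Y)\gg\tau^2\sigma_q(x)\qquad\text{for all }x\in\mathcal B .
\end{equation}
Fix $L$ and $R$, and let $z=(L\gamma_0R)_{ij}$. By \eqref{eq:LR},
$$z/X=as+O(c_1\tau),\qquad z'=(h_LH(t)h_R)_{ij}+O(c_1\tau)=a_0+a_1t+O(c_1\tau).$$
Here $a,a_1\in[1/2,2]$ and $|a_0|\le1$, and these numbers depend only on $L$ and $R$. So for at least one grid point $(s,t)$ we have $|z-x|\le\tau X$ and $|z'-x'|\le\tau$, whatever $\bar g$ is. This grid point is chosen with probability $\gg\tau^2$. Independently, $L\bar gR$ is uniformly distributed in the image of $\Gamma$ modulo $q$, so $z\equiv x\pmod q$ with probability $\sigma_q(x)$. This proves \eqref{eq:cell}.
\smallskip

\noindent\emph{Step 2: smoothing.} Let $\upsilon$ be the uniform probability measure on $\mathcal Y$. For large $X$ we have $|\mathcal Y|\asymp\tau^2X/q^2$. So \eqref{eq:cell} and Lemma \ref{lem:local} give
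\begin{equation}\label{eq:lower}
(\nu*\upsilon)(x)\gg\mathfrak s_q(x)/X\qquad\text{for all admissible }x\in\mathcal B .
\end{equation}
Every ideal of norm at most $A$ contains $q$. Therefore $|1-\widehat\upsilon|\ll A\tau$ on $\MM(A)$. By convexity, the bound of Proposition \ref{prop:minor} holds for $\nu$. With Parseval's identity and \eqref{eq:majorsize} we get
$$\sum_x|\nu(x)-(\nu*\upsilon)(x)|^2=\int_\T|\widehat\nu|^2|1-\widehat\upsilon|^2\ll\frac{A^{-c}}X+A^2\tau^2\meas\MM(A)\ll\frac{A^{-c}}X,$$
provided that $\tau$ is small enough in terms of $A$.
\smallskip

\noindent\emph{Step 3: the exceptional set.} Since $\nu$ vanishes on $\mathcal E$, the last estimate and \eqref{eq:lower} give $\sum_{x\in\mathcal E}\mathfrak s_q(x)^2\ll A^{-c}X$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:local},
$$|\mathcal E|^2\le\sum_{x\in\mathcal E}\mathfrak s_q(x)^2\cdot\sum_{x\in\mathcal B}\mathfrak s_q(x)^{-2}\ll A^{-c}X^2$$
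for all sufficiently large $X$. As $A$ was arbitrary, $|\mathcal E|=o(X)$.
\end{proof}

\section{Frieze patterns of types $\Lambda_5$, $\Lambda_8$, $\Lambda_{10}$ and $\Lambda_{12}$}\label{sec:application}

The energies in Proposition \ref{prop:energy} are all less than $16/25$, so Theorem \ref{thm:main} applies to the four groups $\Gamma_p$. For $p=5$ we can determine the admissible elements explicitly.

\begin{Theorem}\label{thm:five}
\begin{enumerate}
\item[(a)] Every entry $x$ of a frieze pattern of type $\Lambda_5$ lies in $\Z[\phi]$ and satisfies $|x'|\le x$ and $x\not\equiv\phi^2\pmod 2$.
\item[(b)] Let $W>0$. All but $o(X)$ of the $x\in\Z[\phi]$ with $0<x\le X$, $|x'|\le W$ and $x\not\equiv\phi^2\pmod2$ are entries of frieze patterns of type $\Lambda_5$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) The pattern comes from a $5$-angulation \cite[Theorem A]{HJ20}. By \cite[Section 4]{CHJ26}, its entries are obtained by additions and multiplications from $1$ and $\phi$, the lengths of the sides and diagonals of a regular pentagon. Hence $x=m+n\phi$ with integers $m,n\ge0$, and $|x'|\le x$.

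Modulo $2$, right multiplication by $\mu(\phi)$ permutes the five rows
$$(0,1),\quad(1,\phi),\quad(\phi,\phi),\quad(\phi,1),\quad(1,0)$$
cyclically, and $\mu(0)$ interchanges their coordinates. So by \eqref{eq:prop}, every entry is congruent to $0$, $1$ or $\phi$, and none is congruent to $\phi^2=1+\phi$.
\smallskip

\noindent
(b) By Proposition \ref{prop:entries} and Theorem \ref{thm:main}, it suffices to show that $x=m+n\phi$ is admissible for the position $(2,2)$ unless $m$ and $n$ are both odd. For integers $a,b,c$, the $(2,2)$-entry of $\mu(a\phi)\mu(b\phi)\mu(c\phi)$ is
\begin{equation}\label{eq:three}
abc\,\phi^3-(a+c)\phi=abc+(2abc-a-c)\phi .
\end{equation}
By the Chinese remainder theorem we only have to solve $abc\equiv m$ and $a+c\equiv2m-n$ modulo each prime power $\ell^e$. If $\ell$ is odd, or if $\ell=2$ and $n$ is even, then $2m-n$ is congruent to a sum of two units $a$ and $c$, and we solve for $b$. If $\ell=2$ and $n$ is odd, then $m$ is even. In this case we take $a=2$, so that $c$ is odd, and solve $bc\equiv m/2$.
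\end{proof}

The Pisot numbers of degree two in $\Q(\sqrt5)$ are the $x\in\Z[\phi]$ with $x>1$ and $|x'|<1$. Their number up to $X$ is asymptotic to $2X/\sqrt5$, and they are equidistributed in the four classes modulo $2$. This gives the following consequence.

\begin{Corollary}
The number of Pisot numbers $x\le X$ of degree two which occur in frieze patterns of type $\Lambda_5$ is asymptotic to $\frac{3}{2\sqrt5}X$. They have density $3/4$ among all Pisot numbers of degree two in $\Q(\sqrt5)$.
\end{Corollary}

\begin{Example}
The first seven of these Pisot numbers are
$$\phi,\quad1+\phi,\quad1+2\phi,\quad2+2\phi,\quad1+3\phi,\quad2+3\phi,\quad2+4\phi .$$
The numbers $1+\phi$ and $1+3\phi$ are excluded by Theorem \ref{thm:five}\,(a). The other five are entries. They arise from \eqref{eq:three} with $(a,b,c)=(0,0,-1)$, $(1,-1,-1)$, $(1,2,1)$, $(2,-1,-1)$ and $(1,-2,-1)$.
\end{Example}

For even $p$ the rows alternate between two kinds of numbers, as they do for $p=4$ and $p=6$.

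\begin{Theorem}\label{thm:even}
Let $p\in\{8,10,12\}$ and $\OO=\Z[\lambda_p^2]$. For $e\in\{0,1\}$ put
$$E_p^{(e)}=\{x\in\OO:\lambda_p^e\,|x|\in E_p\}.$$
\begin{enumerate}
\item[(a)] In a frieze pattern of type $\Lambda_p$, the odd-numbered rows lie in $E_p^{(0)}$ and the even-numbered rows lie in $\lambda_pE_p^{(1)}$.
\item[(b)] There is an integer $q_0\ge1$ such that the following holds for both values of $e$ and every $W>0$. Among the $x\in\OO$ with $0<x\le X$ and $|x'|\le W$ which are congruent modulo $q_0$ to an element of $E_p^{(e)}$, all but $o(X)$ belong to $E_p^{(e)}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By \eqref{eq:prop}, an entry in row $r$ is the $(2,2)$-entry of a product of $r-1$ matrices $\mu(n\lambda_p)$. So it lies in $\OO$ for odd $r$ and in $\lambda_p\OO$ for even $r$, which proves (a).

Every element of $G_p$ has, up to signs and order, the same entries as an element of the subgroup of index two described in Section \ref{sec:friezes}. Conjugation by $\mu(0)$ preserves this subgroup, and up to signs it interchanges the two diagonal entries and the two off-diagonal entries. Since $\lambda_p\notin k$, Proposition \ref{prop:entries} shows that $E_p^{(0)}$ and $E_p^{(1)}$ are the sets of non-zero $(2,2)$-entries and $(2,1)$-entries of $\Gamma_p$, respectively. Now (b) follows from Theorem \ref{thm:main} and Proposition \ref{prop:energy}.
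\end{proof}

\begin{thebibliography}{99}

\bibitem{A20} L. Andritsch, \emph{A note on friezes of type $\Lambda_p$}, Discrete Math. \textbf{343} (2020), 111880.

\bibitem{BS04} E. Bogomolny and C. Schmit, \emph{Multiplicities of periodic orbit lengths for non-arithmetic models}, J. Phys. A \textbf{37} (2004), 4501--4526.

\bibitem{BK10} J. Bourgain and A. Kontorovich, \emph{On representations of integers in thin subgroups of $\SL_2(\Z)$}, Geom. Funct. Anal. \textbf{20} (2010), 1144--1174.

\bibitem{BK14} J. Bourgain and A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. \textbf{180} (2014), 137--196.

\bibitem{CW90} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. \textbf{56} (1990), 93--110.

\bibitem{CC73} J. H. Conway and H. S. M. Coxeter, \emph{Triangulated polygons and frieze patterns}, Math. Gaz. \textbf{57} (1973), 87--94 and 175--183.

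\bibitem{CHJ26} M. Cuntz, T. Holm and P. J{\o}rgensen, \emph{Finite and infinite frieze patterns from $p$-angulations and a generalization of Weyl groupoids}, arXiv:2603.18975.

\bibitem{D99} F. Dal'bo, \emph{Remarques sur le spectre des longueurs d'une surface et comptages}, Bol. Soc. Brasil. Mat. \textbf{30} (1999), 199--221.

\bibitem{DM88} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. \textbf{57} (1988), 182--208.

\bibitem{FK14} D. A. Frolenkov and I. D. Kan, \emph{A strengthening of a theorem of Bourgain--Kontorovich II}, Mosc. J. Comb. Number Theory \textbf{4} (2014), 78--117.

\bibitem{HJ20} T. Holm and P. J{\o}rgensen, \emph{A $p$-angulated generalisation of Conway and Coxeter's theorem on frieze patterns}, Int. Math. Res. Not. IMRN (2020), 71--90.

\bibitem{H15} S. Huang, \emph{An improvement to Zaremba's conjecture}, Geom. Funct. Anal. \textbf{25} (2015), 860--914.

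\bibitem{K15} I. D. Kan, \emph{A strengthening of a theorem of Bourgain and Kontorovich. III}, Izv. Math. \textbf{79} (2015), 288--310.

\bibitem{KZ22} A. Kontorovich and X. Zhang, \emph{On length sets of subarithmetic hyperbolic manifolds}, arXiv:2201.10955.

\bibitem{L74} A. Leutbecher, \emph{\"Uber die Heckeschen Gruppen $G(\lambda)$. II}, Math. Ann. \textbf{211} (1974), 63--86.

\bibitem{M22} C. T. McMullen, \emph{Billiards, heights, and the arithmetic of non-arithmetic groups}, Invent. Math. \textbf{228} (2022), 1309--1351.

\bibitem{N87} M. V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. \textbf{88} (1987), 257--275.

\bibitem{S87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\end{thebibliography}

\end{document}
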